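\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\X{X_\Omega}
\newcommand\cH{\mathcal H}
\newcommand\cG{\mathcal G}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cL{\mathcal L}
\newcommand\sH{\mathsf H}
\newcommand\sT{\mathsf T}
\newcommand\sX{\mathsf X}
\newcommand\sN{\mathsf N}
\newcommand\sm{\mathsf m}
\newcommand\fl{\mathfrak l}
\newcommand\im{\operatorname{Im}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\dist{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Cantor spectrum for quasi-crystals]{Cantor spectrum for three-dimensional quasi-crystals\\ (Opening a gap at any energy)}
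\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any free minimal action of $\Z^3$ on a Cantor set, an arbitrarily small continuous change of the potential opens a spectral gap of $-\Delta+V$ at any prescribed energy. A generic potential on a three-dimensional quasi-crystal therefore has Cantor spectrum, and its gap labels generate the whole gap-labelling group. The proof builds a network of nearly lossless resonators inside the medium and tunes it by means of random matrices.
\end{abstract}
\maketitle

\section{Introduction}

An electron in a solid is described by a Schr\"odinger operator
$$
H=-\Delta+V
$$
on $\R^p$. For a quasi-crystal, the potential is read along an orbit of a compact minimal $\R^p$-space, the hull \cite{Bel}. As in \cite{BO}, we work with the mapping torus
$$
\X=(\Omega\times\R^p)/\Z^p
$$
of an action of $\Z^p$ on a Cantor set $\Omega$. We assume that the action is free and minimal. A function $V\in C(\X,\R)$ gives an operator $-\Delta+V(\omega,\cdot)$ for each $\omega\in\Omega$. By minimality these operators all have the same spectrum $\sigma(V)$.

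An invariant probability measure $\mu$ on $\Omega$ defines the integrated density of states $\mathcal N(E)$. Its value on a gap of $\sigma(V)$ is the \emph{label} of the gap. Bellissard conjectured that every label lies in the group $\Z[\mu]$ generated by the measures of the compact-open subsets of $\Omega$. For $p=3$ this is a theorem of Bellissard, Kellendonk and Legrand \cite{BKL}. Arguments for all $p$ were given in \cite{BO,BBG,KP}; see \cite{Matui} for their status when $p\geq4$.

Gap-labelling says where the gaps may be, but it does not produce any. The basic converse question is whether a typical Schr\"odinger operator on a quasi-crystal really has the dense set of gaps that $\Z[\mu]$ allows.

In dimension one, Cantor spectrum is generic. This goes back to Moser \cite{Moser} for limit-periodic potentials, and is due to Avila, Bochi and Damanik \cite{ABD1,ABD2} for discrete operators over very general bases. These proofs rest on transfer matrices.

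In higher dimension, several results point the other way. A smooth periodic potential has finitely many gaps \cite{Par}, and the spectrum contains a half-line for generic quasi-periodic trigonometric polynomials \cite{KPS}. Cantor spectrum has been obtained for sums of one-dimensional operators \cite{DFG,HLQZ}, and for lattice operators with monotone potentials and small hopping \cite{KaPS}. The crossed product has real rank zero \cite{Phi}, so a gap can always be opened by some small element of the $C^*$-algebra. Such an element is non-local, however, and this says nothing about potentials.

Our purpose is to settle the question in the physical dimension.

\begin{theorem}\label{main}
Let $\Z^3$ act freely and minimally on a Cantor set $\Omega$. For every $V\in C(\X,\R)$, every $E\in\R$ and every $\varepsilon>0$, there is $V'\in C(\X,\R)$ such that
$$
\|V'-V\|_\infty<\varepsilon\qquad\text{and}\qquad E\notin\sigma(V').
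$$
\end{theorem}

\begin{corollary}\label{generic}
For $V$ in a dense $G_\delta$ subset of $C(\X,\R)$, the spectrum $\sigma(V)$ has empty interior and no isolated point. Moreover the labels of its gaps are dense in $[0,\infty)$ and generate the group $\Z[\mu]$.
\end{corollary}

There is no hypothesis of separability, of small or large coupling, or of approximation by periodic media. We do not prove that every positive element of $\Z[\mu]$ is a label, and the method does not reach $p\geq4$ (Remark \ref{dimension}).

The proof is by contradiction and has three parts. In Section 3 we give the potential a weak singularity at each lattice point. Near such a point, any small non-local perturbation can be imitated by a potential to all orders. In Section 4 we assume that no gap can be opened, and we deduce that space can be filled with overlapping, almost exact bound states of energy $E$. These resonators can be coupled at will to each other and to the medium. In Section 5 we show that a suitable network of resonators makes the medium an insulator. The three parts are put together in Section 6.

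Several ideas are borrowed. Trapping a wave by a slow modulation goes back to Wigner and von Neumann, and the iteration of Section 4 is in the spirit of Nash. Section 5 uses sampling by leverage scores \cite{SS}, the determinantal Wegner estimate of \cite{GV,BHS}, and the intrinsic freeness theorem of \cite{BBvH}. It also uses the Carne--Varopoulos principle that a reversible chain is at most diffusive, and the Clifford mass term familiar from the Koszul complex.

\section{The mapping torus}

We fix here the conventions that keep all our constructions continuous on $\X$. From now on $p=3$. The \emph{cells} are the unit cubes centred at the points of $\Z^3$. We write $D(x,r)$ for a Euclidean ball. Large distances are measured in the $\ell^1$ norm.

\begin{remark}
The shape of the cells plays no role, and $\Z^3$ may be replaced by any lattice $\Gamma\subset\R^3$. The hull of an aperiodic repetitive cut-and-project set with Euclidean internal space factors onto some torus $\R^3/\Gamma$. It is therefore a mapping torus, and Theorem \ref{main} applies to it.
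\end{remark}

We shall need other bases than $\Omega$. Let $Y$ be a compact, metrizable, totally disconnected space with a free action of $\Z^3$. A \emph{field} over $Y$ is a family of functions $(f_y)_{y\in Y}$ on $\R^3$, with $f_{y+n}(x)=f_y(x+n)$, whose restriction to a cell is continuous in $y$. Continuity is meant in $C^1$ for the perturbations $W$ of the potential, and in $L^2$ for wave functions. Fields of operators acting cell by cell are defined likewise. Point sets, and the matrices that we choose, are required to be covariant and locally constant in $y$.

We drop $y$ from the notation, and all bounds are uniform in $y$. Everything is real unless $\mathrm i=\sqrt{-1}$ appears. We write $\|\cdot\|$ for the $L^2$ norm or the operator norm, and $|f|_\Lambda$ for the supremum of the $L^2$ norms of $f$ over the balls of radius $\Lambda$.

An \emph{$r$-net} is a maximal $r$-separated subset of $\Z^3$. Since the action is free, $Y$ has finite clopen partitions such that the visits of an orbit to each piece are as far apart as we wish. Treating the pieces one after the other makes any greedy construction covariant and locally constant. In particular nets exist, and a graph of bounded range and of degree at most $k$ can be coloured with $k+1$ colours.

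\begin{lemma}\label{select}
Let independent random variables be attached covariantly to points of $\R^3$. For each point $q$ of an $L$-net, let $F_q\geq0$ be a function of the variables within distance $C_0L$ of $q$, with $\E F_q\leq1$. Assume that $F_q$ is covariant, and continuous in $y$ uniformly in the variables. Then the variables have covariant, locally constant values such that $F_q\leq C$ for all $q$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Up to an error $1$, we may assume that $F_q$ is locally constant in $y$. Group the variables according to the Voronoi tiles of the net. Colour the tiles with boundedly many colours, so that each $F_q$ involves at most one tile of each colour. A tile is involved in boundedly many $F_q$. By Markov's inequality, its variables have values that multiply the conditional expectation of each of these $F_q$ by at most a constant. We fix the variables in this way, one colour at a time.
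\end{proof}

In particular, local events of small enough probability can all be avoided at once. When an event is defined by an inequality that depends continuously on $y$, we apply the lemma to a continuous cutoff, and so weaken the inequality slightly.

A smooth function is \emph{flat} if it is constant on every ball $D(n,1/3)$, $n\in\Z^3$. Functions on $\Z^3$ are extended to flat functions by a fixed periodic partition of unity.

We shall use two standard devices. Both come from the bound $\|[H,\chi]w\|\leq C\kappa(\|w\|+\|Hw\|)$, valid when the first and second derivatives of $\chi$ are $O(\kappa)$.
\begin{itemize}
\item \emph{IMS localization.} A lower bound $\|w\|\leq K\|Hw\|$ for functions supported in cubes of side $L\gg K$ implies the same bound, with $CK$, for all $w$. One sums over a partition $\sum\chi_q^2=1$.
\item \emph{The Combes--Thomas estimate.} Such a lower bound survives conjugation by $e^\chi$ when $\kappa\ll1/K$. Hence the inverse decays exponentially at rate $c/K$. It then maps fields to fields, and its norm for $|\cdot|_\Lambda$ is $O(K)$ when $\Lambda\geq K$.
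\end{itemize}
The same arguments apply to quadratic forms such as $\|Hw\|^2+\|\Pi w\|^2$, where $\Pi$ acts cell by cell.

\section{Point interactions}

The aim of this section is to imitate non-local operators by potentials. For this, products of solutions must be linearly independent. Products of harmonic functions are not, so we first add a weak singularity to the potential.

\subsection{The singularity}
Let $\Gamma(x)=-1/(4\pi|x|)$. Let $\gamma>-2$ be a non-integer, and let $|f(x)|\leq|x|^\gamma$. We define $\Delta_\gamma^{-1}f$ by integrating $f(x')$ against $\Gamma(x-x')$ minus its Taylor polynomial at $x=0$ of degree $\lfloor\gamma+2\rfloor$. This is a right inverse of $\Delta$. It is compatible with dilations, and $|\Delta_\gamma^{-1}f|\leq C|x|^{\gamma+2}$.

Let $\mathcal A=\{1/2<|x|<1\}$. For $b\in C_0(\mathcal A)$, and for a harmonic polynomial $P$ which is homogeneous of degree $l$, we put
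$$
q_b(x)=\sum_{i\in\Z}2^{-i/2}b(2^ix),\qquad Q_P=\Delta^{-1}_{l+1/2}(q_bP).
$$
Then $Q_P(2x)=2^{l+5/2}Q_P(x)$. On the symmetric square of the space of harmonic polynomials, we define a linear map by
$$
\cL_b(P\odot P')=PQ_{P'}+P'Q_P .
$$

\begin{lemma}\label{baire}
There is $b$ such that, for $S\neq0$, the function $\cL_bS$ is never a polynomial on the unit ball.
\end{lemma}

\begin{proof}
The function $\cL_bS$ is a sum of dyadically homogeneous terms of non-integer degrees. So it suffices to make $\cL_b$ injective.

We view $S\neq0$ as a symmetric polynomial $S(x,x')$. When $b$ tends to the Dirac mass at $z\in\mathcal A$, the function $\cL_bS$ tends, as a distribution on $\mathcal A$, to $\Gamma(x-z)S(x,z)$ plus an analytic function. If $S(\cdot,z)\not\equiv0$, this limit fails to be analytic exactly at $z$. Hence the linear map $b\mapsto\cL_bS$ has infinite rank.

Let $\mathcal S$ be a space of tensors of finite dimension $d$. By compactness there is a finite-dimensional space $F\subset C_0(\mathcal A)$ on which this map has rank at least $d$, for every $S$ in the unit sphere of $\mathcal S$. Given $b_0$, the pairs $(S,b)$ with $S$ in that sphere, $b\in F$ and $\cL_{b_0+b}S=0$ form a semi-algebraic set of dimension less than $\dim F$. Thus injectivity on $\mathcal S$ is a dense condition on $b$. It is also open, and Baire's theorem applies.
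\end{proof}

We fix such a $b$ and write $q=q_b$. Note that $q=O(|x|^{1/2})$. Given $V$ and $E$, we smooth $V-E$ along the leaves, and at each $n\in\Z^3$ we add a copy of $q(\cdot-n)$ cut off to a small ball. This gives a potential $U\in C(\X,\R)$ as close to $V-E$ as we wish. From now on
$$
H=-\Delta+U+W,\qquad\text{where $W$ is a field with }\|W\|_{C^1}\leq1 .
$$
We put $D_n=D(n,r_0)$ and $D'_n=D(n,r_0/2)$. Here $r_0<1/10$ is so small that $U-q(\cdot-n)$ is bounded in $C^1(D_n)$, and that $H\geq2$ on $D_n$ with Dirichlet conditions.

\subsection{Imitation by a potential}
The letter $s$ will always denote a small power of $1/2$. A \emph{point interaction} is a field $B=\bigoplus_nB_n$ of bounded symmetric operators on the spaces $L^2(D(n,s))$. Point interactions commute with flat functions.

\begin{proposition}\label{imitate}
Let $K$ be given and let $s$ be small enough, depending only on $K$ and $U$. For every point interaction $B$ with $\|B\|\leq s^{10}$, there is a field of potentials $w$, supported in the balls $D(n,s)$, with $\|w\|_{C^1}\leq s^6$ and with the following property.

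Let $(A,A')$ be $(B,w)$ or $(w,B)$. Every $u\in H^2_{\rm loc}$ has a modification $u'\in H^2_{\rm loc}$, equal to $u$ outside the balls $D_n$, such that in each $L^2(D_n)$
\begin{align*}
\|u'-u\|&\leq s\,(\|u\|+\|(H+A)u\|),\\
\|(H+A')u'-(H+A)u\|&\leq s^K\|u\|+s\,\|(H+A)u\| .
\end{align*}
If $u$ is a field, so is $u'$.
\end{proposition}

\begin{proof}
We work in $D_0$. Let $G$ be the Dirichlet inverse of $H$ and let $\sT_A=A(1+GA)^{-1}$. We first find $w$ such that
\begin{equation}\label{tmatrix}
|\langle h',(\sT_w-\sT_B)h\rangle|\leq s^{K+1}\|h\|\,\|h'\|
\end{equation}
for all solutions $h,h'$ of $Hh=0$ in $D_0'$.

We use local expansions in the manner of Bers \cite{Bers}. Put $k=K+2$. Let $P$ run over a basis of the homogeneous harmonic polynomials of degrees $l\leq k$. On a small ball $D$, depending on $k$, the equation
$$
h_P=P+\Delta_{l-1/2}^{-1}\big(1_D(U+W)h_P\big)
$$
is solved by contraction in the norm $\sup|h|/|x|^l$. Then $Hh_P=0$ and $h_P=P+O(|x|^{l+3/2})$. It follows that $\Delta h_P=qP+cP+O(|x|^{l+1})$ for a constant $c$. Hence
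$$
h_P=P+P_2+Q_P+O(|x|^{l+11/4}),
$$
where $P_2$ is a homogeneous polynomial of degree $l+2$.

A solution which is $O(|x|^{l-1/2})$ is a harmonic function plus $O(|x|^{l+3/2})$. By induction on $l$, every solution $h$ in $D'_0$ of norm one is therefore of the form $\sum c_Ph_P+O(|x|^{k+1})$, with bounded $c_P$. So \eqref{tmatrix} holds, with room to spare, as soon as $\sT_w$ and $\sT_B$ have the same matrix elements between the $h_P$.

Put $\hat h_P=s^{-l}h_P$. For $|x|\leq1$ we have
$$
(\hat h_P\hat h_{P'})(sx)=p_s(x)+s^{5/2}\cL_b(P\odot P')(x)+O(s^{11/4}),
$$
where $p_s$ is a polynomial of degree at most $2k+2$. By Lemma \ref{baire}, there are test functions $\chi_{PP'}$ in the unit ball which annihilate such polynomials and are dual to the functions $\cL_b(P\odot P')$. For $w(x)=\sum t_{PP'}\chi_{PP'}(x/s)$ we obtain
$$
s^{-3}\langle\hat h_P,\sT_w\hat h_{P'}\rangle=s^{5/2}t_{PP'}+O(s^{11/4}|t|+|t|^2),
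$$
with the corresponding bound on the derivative in $t$. The same expression for $B$ is $O(s^{10})$. The contraction principle gives a solution with $|t|=O(s^{15/2})$. This proves \eqref{tmatrix} and the bound on $w$. Since there is room to spare, the same $w$ serves for nearby $W$ and $B$. So $w$ can be chosen locally constant in $y$.

Now put $f=(H+A)u$. Let $u_1$ be the Dirichlet solution of $(H+A)u_1=f$, and let $u_0=u-u_1$. Then $h=(1+GA)u_0$ solves $Hh=0$, and $u_0'=(1+GA')^{-1}h$ solves $(H+A')u_0'=0$. We have
$$
u_0'-u_0=G(\sT_A-\sT_{A'})h .
$$
If $\varphi$ vanishes on $D_0'$, then $G\varphi$ is a solution in $D'_0$. By \eqref{tmatrix}, the difference $u_0'-u_0$ is therefore $O(s^{K+1}\|h\|)$ in $L^2(D_0\setminus D_0')$. By ellipticity the same holds for its gradient in the interior of this shell.

Take $\chi\in C_c^\infty(D_0)$ equal to $1$ near the closure of $D'_0$, and set $u'=u+\chi(u_0'-u_0)$. Then
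$$
(H+A')u'=f+(A'-A)u_1+[H,\chi](u_0'-u_0),
$$
and both estimates follow.
\end{proof}

\section{Resonators}

Throughout this section we fix $\varepsilon\in(0,1)$ and an integer $m$, and we assume that no gap can be opened:
\begin{equation}\tag{$*$}\label{hyp}
0\in\sigma(U+W)\quad\text{for every }W\in C(\X,\R)\text{ with }\|W\|_\infty<\varepsilon .
\end{equation}
We shall construct $m$ independent solutions for a single potential. Each of them will decay exponentially away from its own sparse set of centres.

\subsection{Frames}
An \emph{$R$-configuration} consists of disjoint sets of \emph{centres} $M_1,\dots,M_m\subset\Z^3$. Each $M_a$ is $90R$-separated and $110R$-dense, and their union is $R/(10m)$-separated. We put $d_a(n)=\dist(n,M_a)$, and we encode the configuration by the sets $M_a$ and the increments of the functions $d_a$.

Let $F_R$ be the closure of the set of all $R'$-configurations with $R'\geq R$. It is a subshift, on which each $d_a$ is defined up to an additive constant. We put
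$$
Y_R=\Omega\times F_R,\qquad F_\infty=\bigcap_RF_R,\qquad Y_\infty=\Omega\times F_\infty .
$$
By compactness, an open condition that holds on $Y_\infty$ holds on $Y_R$ for large $R$. A point of $F_\infty$ has the following properties.
\begin{itemize}
\item[(a)] There is at most one centre altogether.
\item[(b)] If $M_a$ is empty, then $d_a$ decreases by $1$ at each step of some infinite path.
\item[(c)] Its orbit closure contains a fixed point without centres.
\end{itemize}
For (c), note that on a ball of radius at most $R$ each $d_a$ is the minimum of boundedly many functions $|x-j|_1$. It is thus affine, with slopes $\pm1$, off boundedly many planes. Hence in the limit there are arbitrarily large balls on which all the $d_a$ are affine.

Given numbers $\delta_1\geq\delta_2\geq\dots>0$, we use the flat weights $f_a=e^{-\delta_ad_a}$. We also fix a closed ball $K_0\subset D(0,1/3)$ disjoint from $\overline{D_0}$, and put $K_j=K_0+j$.

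\begin{definition}
An \emph{$a$-frame} consists of numbers $\delta_1,\dots,\delta_a$ and of the following fields over some $Y_R$: a potential $W$ with $\|W\|_{C^1}<\varepsilon$, functions $\psi_1,\dots,\psi_a$, and vectors $e_j\in L^2(K_j)$ for $j\in M_1\cup\dots\cup M_a$. With the notation
$$
H_b=H+\sum_{c<b}\ \sum_{j\in M_c}e_j\otimes e_j,\qquad\Psi_b=f_b\psi_b,
$$
we require that
\begin{enumerate}
\item $H_b\Psi_b=0$ for $b\leq a$;
\item $\psi_1,\dots,\psi_a$ are linearly independent on every $D'_n$;
\item $\langle e_j,\psi_b\rangle\neq0$ for $j\in M_b$.
\end{enumerate}
\end{definition}

By compactness the last two conditions hold uniformly. For fields which satisfy the first condition only approximately, we call $|f_b^{-1}H_b\Psi_b|_1$ the \emph{defect} of $\psi_b$.

\begin{lemma}\label{liouville}
Consider an $a$-frame at a point of $Y_\infty$. Let $v$ have polynomial growth and satisfy $H_{a+1}v=0$. If $v$ is a linear combination of $\Psi_1,\dots,\Psi_a$ on $D_0'$, then $v=0$.
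\end{lemma}

\begin{proof}
By unique continuation, $v=\sum c_b\Psi_b$ everywhere except perhaps in $K_j$, where $j$ is the centre if there is one. By (b) and uniform independence, $c_b\neq0$ forces exponential growth unless $M_b$ is non-empty. This settles the case where $M_1\cup\dots\cup M_a$ is empty.

If $j\in M_b$ with $b\leq a$, then $H\Psi_b=0$. The function $z=v-c_b\Psi_b$ has compact support and satisfies $Hz=-\langle e_j,v\rangle e_j$. Pairing with $\Psi_b$ gives $\langle e_j,v\rangle=0$. Hence $Hz=0$, and so $z=0$. Finally $\langle e_j,v\rangle=0$ gives $c_b=0$.
\end{proof}

\subsection{Observability}
Let $\pi_{a,n}$ be the orthogonal projection onto the complement of $\psi_1,\dots,\psi_a$ in $L^2(D(n,s))$, and let $\Pi_a=\bigoplus_n\pi_{a,n}$. Below, $N$ denotes exponents which may depend on the frames already built, but not on $s$.

We recall the doubling estimate \cite{GL}. If $Hf=0$ in $D_n$ and $\|f\|_{D_n'}\geq\theta\|f\|_{D_n}$, then $\|f\|_{D(n,s)}\geq s^{N(\theta)}\|f\|_{D'_n}$ for small $s$. Subtracting a Dirichlet solution, we get for every $f\in H^2(D_n)$
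\begin{equation}\label{doubling}
\|f\|_{D'_n}\leq\theta\|f\|_{D_n}+s^{-N(\theta)}\big(\|f\|_{D(n,s)}+\|Hf\|_{D_n}\big).
\end{equation}
In particular, suppose that bounded fields $\psi_b$ are uniformly independent on the balls $D_n'$ and have defects at most $s^{2N}$, with $N$ large. Then
\begin{equation}\label{gram}
\Big\|\sum c_b\psi_b\Big\|_{D(n,s)}\geq s^N|c| .
\end{equation}

\begin{lemma}\label{observe}
Let an $a$-frame be given. After increasing $R$, there are $\kappa>0$ and $N$ such that the following holds for small $s$. Replace $W,\psi_1,\dots,\psi_a$ by any fields within distance $\kappa$ of them, with defects at most $s^{2N}$. Let $f$ be a flat weight such that the first and second derivatives of $\log f$ are at most $\kappa$. Let $B$ be a point interaction with $\|B\|\leq s^{2N}$. Then
\begin{equation}\label{obs}
\|v\|\leq s^{-N}\big(\|(fH_{a+1}f^{-1}+B)v\|+\|\Pi_av\|\big),\qquad v\in H^2(\R^3).
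\end{equation}
\end{lemma}

\begin{proof}
Let $p_n(v)$ be the distance in $L^2(D_n')$ from $v$ to the span of the $\psi_b$. We claim that, for the frame itself and for large $R$,
\begin{equation}\label{coarse}
\|v\|^2\leq C\Big(\|H_{a+1}v\|^2+\sum_np_n(v)^2\Big).
\end{equation}
Otherwise there are points of $Y_{R_i}$, with $R_i\to\infty$, and unit vectors $v_i$ for which the bracket is at most $\epsilon_i\to0$. Write $\|\cdot\|_n$ for the $L^2$ norm on the cell of $n$. Summing over all possible $n_i$ shows that some $n_i$ satisfies
$$
\sum_n\frac{\|v_i\|_n^2+\epsilon_i^{-1}\big(\|H_{a+1}v_i\|_n^2+p_n(v_i)^2\big)}{(1+|n-n_i|)^4}\leq C\|v_i\|_{n_i}^2 .
$$
Translate $n_i$ to $0$ and normalize on that cell. By elliptic compactness, we obtain a non-zero limit at a point of $Y_\infty$ which contradicts Lemma \ref{liouville}. This proves \eqref{coarse}. That inequality does not involve $s$. It survives small changes of $W$ and of the $\psi_b$, conjugation by $f$, and the addition of $B$.

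Next, write $\pi_{a,n}v=v-\sum c_b\psi_b$ on $D(n,s)$, and let $z=v-\sum c_b\psi_b$ on the whole of $D_n$. By independence, $|c|\leq C(\|z\|_{D_n'}+\|v\|_{D_n})$. Apply \eqref{doubling} to $z$ with $\theta$ small. This gives
$$
p_n(v)\leq\|z\|_{D_n'}\leq C\theta\|v\|_{D_n}+2s^{-N(\theta)}\big(\|\pi_{a,n}v\|+\|(H+B)v\|_{D_n}\big).
$$
On $D_n$ the operator $fH_{a+1}f^{-1}$ is equal to $H$. We insert this bound in \eqref{coarse} and absorb the first term.
\end{proof}

All later modifications will be so small that the data stay within $\kappa/2$ of each earlier frame, where $\kappa$ belongs to that frame. Likewise $\delta_{a+1}$ will be so small that Lemma \ref{observe} applies to $f=f_{a+1}$.

For vectors $g$ and $e\neq0$ we put
$$
\beta(g,e)=\frac{g\otimes e+e\otimes g}{\|e\|^2}-\frac{\langle g,e\rangle\,e\otimes e}{\|e\|^4}.
$$
This operator is symmetric, maps $e$ to $g$, and has norm at most $3\|g\|/\|e\|$.

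\begin{lemma}\label{correct}
Let $a'$ be $a$ or $a+1$. Let $W,\psi_1,\dots,\psi_a$ be close to an $a$-frame as above, and let $\psi_1,\dots,\psi_{a'}$ be bounded and uniformly independent on the balls $D_n'$. There is $N$, depending only on the frames and on these bounds, with the following property. If $s$ is small and all defects are at most $\rho\leq s^{3N}$, then there are a point interaction $B$ and fields $\psi'_b$ such that
$$
(H_b+B)f_b\psi_b'=0,\qquad\|B\|+|\psi_b'-\psi_b|_1\leq s^{-N}\rho\qquad(b\leq a').
$$
\end{lemma}

\begin{proof}
We start from $B=0$ and treat $b=1,\dots,a'$ in turn. Let $\Pi=\bigoplus\pi_n$ be the projection $\Pi_{b-1}$ formed with $\psi_1',\dots,\psi_{b-1}'$. Put
$$
L=f_b^{-1}H_bf_b+B,\qquad v=(LL^*+\Pi)^{-1}L\psi_b,\qquad\psi'_b=\psi_b-L^*v .
$$
Then $L\psi_b'=\Pi v$. By \eqref{obs} and the Combes--Thomas estimate, $|v|_1+|L^*v|_1\leq s^{-N}\rho$. By \eqref{gram}, $\|\pi_n\psi_b'\|\geq s^N$.

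We subtract $\beta(\pi_nv,\pi_n\psi_b')$ from $B_n$. This makes the equation for $\psi'_b$ exact. It does not affect the earlier equations, since $\pi_n$ annihilates the earlier functions.
\end{proof}

\subsection{Existence of frames}

\begin{proposition}\label{frames}
Under the hypothesis \eqref{hyp}, there is an $m$-frame.
\end{proposition}

\begin{proof}
The potential $W=0$ is a $0$-frame. Given an $a$-frame with $a<m$, we build an $(a+1)$-frame whose first $a$ functions and whose potential are arbitrarily close to the given ones.

\emph{Step 1: an approximate solution.} Let $z\in F_\infty$ be a fixed point without centres. The restriction of $W$ to $\Omega\times\{z\}$ is a continuous function on $\X$. By \eqref{hyp}, $0$ lies in the spectrum of $H_{a+1}=H$ at each point of $\Omega\times\{z\}$. By (c), $0$ lies in the spectrum of $H_{a+1}$ at each point of $Y_\infty$.

Let $\rho_0>0$ be small. By compactness there are $\Lambda_0$ and $R$ such that each point of $Y_R$ has a unit vector supported within distance $\Lambda_0$ of the origin, whose image under $H_{a+1}$ has norm much less than $\rho_0$. We choose these vectors locally constant, and add their translates along a $3\Lambda_0$-net. We obtain a field $u$ with
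$$
|u|_{\Lambda_0}\leq C_0,\qquad|H_{a+1}u|_{\Lambda_0}\leq\rho_0,
$$
where $C_0$ is absolute. At every $y$, it has norm at least $1$ on some ball of radius $\Lambda_0$.

\emph{Step 2: an exact solution.} Lemma \ref{correct} does not apply to $u$, which may vanish on large sets. The remedy is to add to $u$ a large multiple of the part of the error that cannot be inverted. Then $u$ is large wherever it needs to be.

Fix $\alpha=1/30$, and a number $c>0$ which is small in terms of the exponents $N$. To $\rho\leq\rho_0$ we associate
$$
\eta=\rho^\alpha,\qquad\Lambda=\max(\Lambda_0,\eta^{-2}),\qquad\rho^c/2<s\leq\rho^c .
$$
We write $\lesssim$ for inequalities up to a factor $s^{-N}$. Suppose that the defects of $\psi_1,\dots,\psi_a$ are at most $\rho^2$, that $|u|_{\Lambda_0}\leq2C_0$, and that $|H_{a+1}u|_\Lambda\leq\rho$. We shall pass from $\rho$ to $\rho'=\rho^{1+\alpha/10}$.

Lemma \ref{correct} makes the first $a$ equations exact, at the price of a point interaction $B^0$ with $\|B^0\|\leq\rho^{3/2}$. Put $\sH=H_{a+1}+B^0$ and $\Pi=\Pi_a=\bigoplus\pi_n$. Since $|u|_\Lambda\leq C\eta^{-3}$, we have $|\sH u|_\Lambda\leq2\rho$. Let
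$$
v=(\eta^{-2}\sH^2+\Pi)^{-1}\sH u,\qquad g_n=\pi_nv .
$$
By \eqref{obs}, the form $\eta^{-2}\|\sH\cdot\|^2+\|\Pi\cdot\|^2$ is at least $s^{2N}/2$. Its Combes--Thomas rate is of order $\eta s^N$, which is larger than $1/\Lambda$. Therefore
$$
|v|_\Lambda\lesssim\rho,\qquad|\sH v|_\Lambda\lesssim\eta\rho .
$$

Let $(\chi_q)$ be a flat partition of unity at scale $\Lambda$, with bounded overlap. Let $\tau=\sum\tau_q\chi_q$, where the $\tau_q$ are independent and uniform in $[0,1]$. We put
$$
u_1=u-\eta^{-2}\sH v+\eta^{-1/2}\tau v .
$$
Then $|u_1-u|_\Lambda\lesssim\rho/\eta$, and
$$
\sH u_1=\sum_ng_n+\eta^{-1/2}\sH(\tau v),\qquad|\eta^{-1/2}\sH(\tau v)|_\Lambda\lesssim\eta^{1/2}\rho .
$$
Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. With $\iota=\rho^2\Lambda^{-2}$, we set
$$
\theta_n=\theta\Big(\frac{\eta^{1/4}\|\pi_nu_1\|}{\|g_n\|+\iota}\Big),\qquad B^1_n=-\theta_n\,\beta(g_n,\pi_nu_1).
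$$
Thus $\|B^1\|\leq3\eta^{1/4}$, and $B^1$ annihilates $\psi_1,\dots,\psi_a$.

The vector $\pi_nu_1$ is a fixed vector plus $\eta^{-1/2}\tau(n)g_n$, and $\tau(n)$ has a bounded density. So if $\|g_n\|\geq\iota$, the probability that $\theta_n\neq1$ is $O(\eta^{1/4})$. The terms with $\|g_n\|<\iota$ contribute $O(\rho^2)$ to the norm $|\cdot|_\Lambda$. We apply Lemma \ref{select} to the sums of $(1-\theta_n)^2\|g_n\|^2$ over balls of radius $3\Lambda$. It gives a choice of $\tau$ such that
$$
|(\sH+B^1)u_1|_\Lambda\lesssim\eta^{1/8}\rho .
$$

Since $c$ is small, $\|B^0+B^1\|\leq s^{10}$. By Proposition \ref{imitate} with $K\geq5/c$, we replace $B^0+B^1$ by a potential, which we add to $W$, and we modify all $a+1$ functions accordingly. The defects of the first $a$ functions become at most $\rho^4$. The new $u$ satisfies $|H_{a+1}u|_\Lambda\lesssim\eta^{1/8}\rho$.

Passing from $\Lambda$ to the radius $\Lambda'$ associated with $\rho'$ costs a factor $C(\Lambda'/\Lambda)^{3/2}\leq C\rho^{-\alpha/100}$. Since $1/8-1/100>1/10$, the bounds on the defects and on $H_{a+1}u$ now hold with $\rho'$.

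In this step $W$ has moved by $O(s)$ in $C^1$, each $\psi_b$ by $O(s)$ in $|\cdot|_1$, and $u$ by $O(s)$ in $|\cdot|_{\Lambda_0}$. No constant depends on $\Lambda_0$. For small $\rho_0$ the iteration can therefore be continued indefinitely, with total displacement $O(\rho_0^c)$. Its limit is an $a$-frame together with a field $u$ which solves $H_{a+1}u=0$ and is non-zero at every $y$.

\emph{Step 3: the weight.} By Lemma \ref{liouville}, the functions $\psi_1,\dots,\psi_a,u$ are independent on $D_0'$ at each point of $Y_\infty$. After increasing $R$, this holds uniformly on $Y_R$. Put $\psi_{a+1}=u$. Its defect for the weight $f_{a+1}$ is $O(\delta_{a+1})$.

Suppose that all $a+1$ defects are at most $\rho$. We apply Lemma \ref{correct} with $a'=a+1$, and then Proposition \ref{imitate}, taking for $s$ a small fixed power of $\rho$. This reduces the defects to $\rho^2$ and moves the data by $O(s)$. For small $\delta_{a+1}$ the iteration converges to exact solutions, which are still independent.

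Finally we put $e_j=1_{K_j}\psi_{a+1}$ for $j\in M_{a+1}$. By (a) and unique continuation, $e_j\neq0$ on $Y_\infty$, and hence on $Y_R$ for large $R$.
\end{proof}

We fix an $m$-frame. Every covariant, locally constant $R$-configuration over $\Omega$, with $R$ large, defines a map $\Omega\to Y_R$, and we pull the frame back along it. For $j\in M_a$, let $\chi_j$ be a flat cutoff, equal to $1$ within distance $40R$ of $j$ and to $0$ beyond $41R$. The \emph{resonator} at $j$ is
$$
u_j=e^{15\delta_aR}\chi_j\Psi_a ,
$$
where $d_a$ is normalized to vanish on $M_a$.

\begin{lemma}\label{leak}
For large $R$, the matrix $(\langle e_i,u_j\rangle)$ is invertible on $\ell^2$. Moreover, for $j\in M_a$ and every centre $k$,
$$
\|u_j\|\leq Ce^{15\delta_aR},\qquad\|Hu_j\|\leq e^{-20\delta_aR},\qquad|\langle u_k,Hu_j\rangle|\leq Ce^{-5\delta_mR}.
$$
\end{lemma}

\begin{proof}
Put $\tilde u_j=\chi_j\Psi_a$. These vectors are bounded in $L^2$. The matrix $(\langle e_i,\tilde u_j\rangle)$ has boundedly many entries in each row and column. Its diagonal is bounded away from $0$, and its other entries tend to $0$ as $R\to\infty$. So this matrix and its principal submatrices have bounded inverses on $\ell^2$ and on $\ell^\infty$.

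Let $\nu_a$ be the supremum of $\|H\tilde u_j\|$ over $j\in M_a$. We have $H\Psi_a=-\sum x_ie_i$, where $i$ runs over $M_1\cup\dots\cup M_{a-1}$ and the numbers $x_i=\langle e_i,\Psi_a\rangle$ are bounded. Pair this equation with the vectors $\tilde u_i$ for the same centres. We get $\sup|x_i|\leq CR^2\max_{b<a}\nu_b$. Hence
$$
\nu_a\leq CR^2\big(e^{-40\delta_aR}+\max_{b<a}\nu_b\big),
$$
and by induction $\nu_a\leq R^Ce^{-40\delta_aR}$. This gives the second bound. For the third, let $H$ act on the resonator with the larger $\delta$.
\end{proof}

\section{Networks}

This section is independent of Sections 3 and 4. Let $\hat H=-\Delta+A$, where $A$ is a field over $\Omega$ of bounded symmetric operators acting cell by cell. Let $\lambda$ be a large number. Let $\varphi_i$ be fields of vectors, each supported in one cell, with at most $\lambda$ of them per cell. We write $\Phi$ for the operator with columns $\varphi_i$, and we assume that
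\begin{equation}\label{hypnet}
\|\Phi\|\leq1,\qquad\|w\|\leq\lambda\big(\|\hat Hw\|+\|\Phi^*w\|\big)\quad\text{for }w\in H^2(\R^3).
\end{equation}

\begin{theorem}\label{network}
There are absolute constants $K_*$ and $M_*$ with the following property. Let $\lambda$ be large in terms of $\|A\|$, and let $10\leq R\leq\lambda^{1/3}$. Place $M_*$ \emph{nodes} at each point of an $R$-net. Then one can choose
\begin{itemize}
\item numbers $t_i\in[0,1/\lambda]$;
\item a symmetric matrix $h$ on the nodes, with $\|h\|\leq\lambda^{K_*}$, which only couples nodes at distance at most $4R$;
\item an operator $\Phi_0$ whose column at each node is either $0$ or some $\varphi_i$ located within distance $3R$ of that node;
\end{itemize}
in such a way that
$$
\begin{pmatrix}\hat H+\sum t_i\,\varphi_i\otimes\varphi_i&\Phi_0\\ \Phi_0^*&h\end{pmatrix}
$$
has an inverse of norm at most $\lambda^{K_*}$.
\end{theorem}

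The idea is as follows. We attach absorbing ports to the medium, at mutual distance $r$, so that waves die out over a length $\ell$. Couplings of range about $\ell$ between the ports can then open a gap. There is room to wire such couplings only if $\ell\ll r^2$. Ballistic motion gives $\ell\approx r^3$, whereas diffusion gives $\ell\approx r^{3/2}$. So we must first make the medium diffusive, in operator norm.

The conclusion is stable under very small perturbations, so we may assume that $A$ and $\Phi$ are locally constant in $\omega$. In this section the exponent in $\lambda^C$ is always absolute. We put $T=\lambda^{1/20}$, $J=7000$, and
$$
r_j=\lambda\,(T^{1/3}/\log\lambda)^{j-1},\qquad\ell_j=\lambda^{45}(T^{1/2}\log^4\lambda)^{j-1},\qquad L=\lambda\ell_J .
$$
The ratio $\ell_j/r_j^2$ decreases by a factor of at least $\lambda^{1/150}$ at each step. Hence
\begin{equation}\label{room}
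L\leq r_J^2/\lambda .
\end{equation}

\subsection{The cut operators}
Colour an $L$-net with an absolute number $m'$ of colours, so that points of the same colour are $100L$ apart. Let $O_a$ be the union of the cubes of side about $10L$, made of cells, which are centred at the points of colour $a$. For $I\subset\{1,\dots,m'\}$, let $H_I$ be the Dirichlet restriction of $\hat H$ to $O_I=\bigcap_{a\in I}O_a$. Thus $H_\emptyset=\hat H$, and the other $H_I$ are direct sums over bounded boxes.

We enlarge the family $(\varphi_i)$ as follows. Divide each cell into cubes of a small fixed side $c_0$, and introduce one new index for each small cube. We define the columns of an operator $\Phi_I$.
\begin{itemize}
\item At an old index, the column is $\varphi_i$ if its cell lies in $O_I$, and $0$ otherwise.
\item At a new index, it is the normalized indicator function of the small cube if its cell lies in $O_I$ and within distance $\lambda^2$ of $\partial O_I$, and $0$ otherwise.
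\end{itemize}
Then $\|\Phi_I\|\leq2$, the new columns vanish for $I=\emptyset$, and
\begin{equation}\label{cutobs}
\|w\|\leq C\lambda\big(\|H_Iw\|+\|\Phi_I^*w\|\big).
\end{equation}
Indeed, by Poincar\'e's inequality the norm of $w$ on the boundary layer is at most $\|\Phi_I^*w\|+Cc_0\|\nabla w\|$. For the rest of $w$, we apply \eqref{hypnet} after a cutoff with derivatives $O(\lambda^{-2})$. The errors are $O(c_0+1/\lambda)(\|w\|+\|H_Iw\|)$, and can be absorbed.

\begin{definition}
A \emph{system} is a real self-adjoint operator $\cH$ on $L^2(O_I)\oplus\ell^2(\mathcal Z)$, together with a real operator $P$ from $\ell^2(\cP)$ to that space, with $\|P\|\leq2$. The auxiliary coordinates $\mathcal Z$ and the \emph{ports} $\cP$ are located at points of $\R^3$.

The ports have \emph{spacing} $r$ if a ball of radius $r$ contains at most an absolute number of them. The system has \emph{range} $\ell$ if $\cG=(\cH-\mathrm iPP^*)^{-1}$ exists and
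$$
\|1_S\,\cG\,1_{S'}\|\leq\lambda^Ce^{-\dist(S,S')/\ell}\qquad\text{for all }S,S'\subset\R^3 .
$$
\end{definition}

We shall treat the $2^{m'}$ operators $H_I$ together, always making the same choices for all of them.

\subsection{The first ports}
We need two known inequalities. The first is \cite[Lemma 2]{GV}: if $Z$ is an $n\times n$ matrix with $\im Z>0$, then
\begin{equation}\label{gv}
\int_{\R^n}\det\im\big(\operatorname{diag}(t)-Z\big)^{-1}dt\leq\pi^n .
\end{equation}
The second is the matrix Bernstein inequality \cite{Tropp}. Let $Z_i$ be independent centred self-adjoint $n\times n$ matrices with $\|Z_i\|\leq a$ and $\|\sum\E Z_i^2\|\leq b$. Then $\|\sum Z_i\|\geq x$ has probability at most $2n\exp(-x^2/(2b+ax))$.

\begin{lemma}\label{ports}
There are numbers $t_i\in[0,1/\lambda]$ and a set of indices $\cP_1$ of spacing $r_1$ with the following property. For every $I$, the operator $\cH_I=H_I+\Phi_I\operatorname{diag}(t)\Phi_I^*$ and the restriction $P$ of $\Phi_I$ to $\ell^2(\cP_1)$ form a system of range $\ell_1$.
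\end{lemma}

\begin{proof}
Cover $\R^3$ by cubes $\cQ$ of side about $10\lambda^{23}$, made of cells and centred on a $\lambda^{23}$-net. For each $I$ and each $\cQ$ we shall find a set of indices in $\cQ$, of spacing $\lambda$, such that
\begin{equation}\label{localports}
\|w\|\leq\lambda^{22}\big(\|\cH_Iw\|+\|P^*w\|\big)\quad\text{for $w$ supported in }\cQ .
\end{equation}
We then take for $\cP_1$ the union of these sets. By IMS localization, \eqref{localports} holds for all $w$ up to a constant. Since $\|P^*w\|^2\leq\|w\|\,\|(\cH_I-\mathrm iPP^*)w\|$, we get $\|\cG\|\leq C\lambda^{44}$. The Combes--Thomas estimate gives the range.

Let the $t_i$ be independent and uniform in $[0,1/\lambda]$. Put $\eta=\lambda^{-20}$ and
$$
G=\big(H_I+\Phi_I(\operatorname{diag}(t1_\cQ)-\mathrm i\eta)\Phi_I^*\big)^{-1},\qquad\Theta=\eta+\im\Phi_I^*G\Phi_I .
$$
The inverse exists by \eqref{cutobs}, and $\eta\leq\Theta\leq2/\eta$. We have $\eta\|\Phi_I^*G^*\Phi_Ix\|^2\leq\langle x,\Theta x\rangle$. So \eqref{cutobs} gives $\|G^*\Phi_Ix\|^2\leq C\lambda^2\eta^{-1}\langle x,\Theta x\rangle$. By duality, if $w$ is supported in $\cQ$ and $c=\Phi_I^*w$, then
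\begin{equation}\label{theta}
\langle c,\Theta^{-1}c\rangle\leq C\lambda^2\eta^{-1}\|G^{-1}w\|^2\leq C\lambda^{22}\|\cH_Iw\|^2+C\lambda^{-18}\|c\|^2 .
\end{equation}

For a finite set $S$ of indices in $\cQ$, the principal submatrix $(\Phi_I^*G\Phi_I)_S$ has the form $(\operatorname{diag}(t)-Z)^{-1}$, where $Z$ does not depend on $(t_i)_{i\in S}$ and $\im Z>0$, or is a limit of such matrices. By \eqref{gv}, Fatou's lemma and the expansion in principal minors,
$$
\E\det(1+\Theta_S)\leq(2+\pi\lambda)^{|S|}.
$$
Cut $\cQ$ into $O(\lambda^{66})$ boxes of side about $\lambda$. Each box contains $O(\lambda^4)$ indices. In each box, choose a set $S$ which maximizes $\lambda^{-7|S|}\det(1+\Theta_S)$. The maximum is at least $1$. Hence the probability that $|S|\geq100$ is at most $\sum_{k\geq100}(C\lambda^{-2})^k$. By Lemma \ref{select} we may fix $t$ so that $|S|<100$ for all boxes, all $\cQ$ and all $I$.

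Let $S_*$ be the union of the sets $S$ in $\cQ$, and let $\Xi=(\Theta^{-1}+1_{S_*})^{-1}$. If $i\notin S$ lies in the box of $S$, maximality gives
$$
1+\Xi_{ii}\leq1+\big((\Theta^{-1}+1_S)^{-1}\big)_{ii}=\frac{\det(1+\Theta_{S\cup\{i\}})}{\det(1+\Theta_S)}\leq\lambda^7 .
$$
If $i\in S$, then $\Xi_{ii}\leq1$.

Now retain each index in $\cQ$ independently with probability $\lambda^{-5}$, and let $S'$ be the retained set. Consider
$$
\Xi^{1/2}(1_\cQ-\lambda^51_{S'})\,\Xi^{1/2}.
$$
This is a sum of independent centred matrices, acting on a space of dimension at most $\lambda^C$, with $a=\lambda^{12}$ and $b=2\lambda^{32}$. With probability close to $1$, its norm is at most $\lambda^{17}$ and $S'$ has fewer than $100$ elements in each box. For such a choice,
$$
\|c\|^2\leq\lambda^5\|1_{S'}c\|^2+\lambda^{17}\big(\|1_{S_*}c\|^2+\langle c,\Theta^{-1}c\rangle\big).
$$
Together with \eqref{theta} and \eqref{cutobs}, this gives \eqref{localports} for the set $S_*\cup S'$.
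\end{proof}

\subsection{Cavities}
We now connect the ports to random matrices, which scatter the waves and let only a fraction $1/T$ of them escape.

Suppose that the ports $\cP_j$ have spacing $r_j$. Put $k=\lceil\lambda\rceil$ and $\varrho_j=c\,r_j\lambda^{1/3}$. To each point $q$ of a $\varrho_j$-net we attach a \emph{cavity}, that is, $k$ new coordinates. They are located within $\varrho_j/3$ of $q$, with spacing $r_j$. Among them we select $\lceil k/T\rceil$ coordinates with spacing $r_{j+1}$. The selected coordinates form the new set of ports $\cP_{j+1}$, and $P'$ is their inclusion.

Each old port is assigned to a nearest cavity. For $j\geq2$ the distance is measured from the centre of its old cavity, so that all the ports of one old cavity go to the same new one. For small $c$, a cavity receives at most $\theta k$ ports, where $\theta$ is a small absolute constant. Let $\mathsf V$ send the old ports to distinct coordinates of their cavities, outside $\cP_{j+1}$. Given symmetric $k\times k$ matrices $\sX_q$, we put $\sX=\bigoplus\sX_q$ and
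$$
\cH'=\begin{pmatrix}\cH&P\mathsf V^*\\ \mathsf VP^*&\sX\end{pmatrix}.
$$

\begin{proposition}\label{diffusion}
Let $j<J$, and suppose that the $2^{m'}$ systems $(\cH,P)$ have range $\ell_j$. Then there is $\sX$, with $\|\sX\|\leq3$, such that all the systems $(\cH',P')$ have range $\ell_{j+1}$.
\end{proposition}

The proof uses the following result \cite[Theorem 2.1]{BBvH}. Let $Z=A_0+\sum g_\alpha A_\alpha$, where the $A_\alpha$ are self-adjoint $n\times n$ matrices and the $g_\alpha$ are independent standard Gaussians. Let $Z_{\rm free}=A_0\otimes1+\sum A_\alpha\otimes s_\alpha$, where $(s_\alpha)$ is a free semicircular family. Put $\sigma^2=\|\sum A_\alpha^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $Z$. Then, with probability at least $1-e^{-x^2}$, the spectrum of $Z$ lies within distance
\begin{equation}\label{bbvh}
C\big(\sqrt{v\sigma}\,(\log n)^{3/4}+vx\big)
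\end{equation}
of the spectrum of $Z_{\rm free}$.

\begin{proof}[Proof of Proposition \ref{diffusion}]
Write $\ell=\ell_j$. Since $\varrho_j\leq\ell$, in the estimates we may regard a whole cavity as located at its centre.

\emph{Step 1: the mean field.} For a sequence of complex scalars $\Sigma=(\Sigma_q)$, let $\mathcal M(\Sigma)$ be the operator $\cH'-\mathrm iP'P'^*$ with $\sX$ replaced by $-\Sigma$. The Schur complement of the cavity block in $\mathcal M(\mathrm i)$ is $\cH-\mathrm iPP^*$. So $\mathcal M(\mathrm i)$ is invertible, and its inverse has the decay of range $\ell$.

Let $\sm(\Sigma)$ be the cavity block of $\mathcal M(\Sigma)^{-1}$. It is equal to its transpose, and
\begin{equation}\label{ward}
\im\sm=\sm^*(\im\Sigma+P'P'^*)\,\sm .
\end{equation}
In particular $\|\sm(\mathrm i)\|\leq1$.

Let $\chi$ be $1$-Lipschitz. The norm of $e^{z\chi}\sm(\mathrm i)e^{-z\chi}$ is at most $1$ for imaginary $z$, and at most $\lambda^C$ for $|\operatorname{Re}z|\leq1/(2\ell)$. By the three lines theorem it is at most $2$ for $|\operatorname{Re}z|\leq\gamma$, where $\gamma=1/(\ell\log^2\lambda)$. A Neumann series then gives
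\begin{equation}\label{mbound}
\|e^{z\chi}\sm(\Sigma)e^{-z\chi}\|\leq4\qquad\text{for }|\operatorname{Re}z|\leq\gamma,\quad\|\Sigma-\mathrm i\|_\infty\leq1/4 .
\end{equation}
The same series shows that $\mathcal M(\Sigma)^{-1}$ decays at rate $\gamma$.

We have $\sm=-1/\Sigma_q$ on all but $2\theta k$ coordinates of the cavity $q$. So $k^{-1}\Tr\sm_{qq}=-1/\Sigma_q+O(\theta)$, holomorphically in $\Sigma$. The map $\Sigma_q\mapsto(\Sigma_q+k^{-1}\Tr\sm_{qq})/2$ is therefore a contraction of the ball $\|\Sigma-\mathrm i\|_\infty\leq1/8$. From now on $\Sigma$ is its fixed point, so that
$$
\Sigma_q=k^{-1}\Tr\sm_{qq}.
$$

\emph{Step 2: a reversible walk.} Put $F(q,q')=k^{-1}\|\sm_{qq'}\|_{\rm HS}^2$. This kernel is symmetric, because $\sm$ is equal to its transpose. The trace of \eqref{ward} over a cavity gives
$$
F(\im\Sigma)\leq(1-c/T)\im\Sigma .
$$
Hence $1-F\geq c/T$ on $\ell^2$. Moreover $\Gamma=(1-F)^{-1}$ has non-negative entries, with row sums $O(T)$.

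By \eqref{mbound}, $\sum_{q'}F(q,q')e^{2\gamma|q-q'|}\leq16$. Since $F$ is symmetric, the real part of $e^{\kappa\chi}Fe^{-\kappa\chi}$ has entries $F(q,q')\cosh\kappa(\chi(q)-\chi(q'))$. For $\kappa\leq\gamma$, it differs from $F$ by $O(\kappa^2/\gamma^2)$. Taking $\kappa=c\gamma T^{-1/2}$, we obtain $\Gamma(q,q')\leq CTe^{-\kappa|q-q'|}$.

Put $\kappa'=\kappa/\log^{3/2}\lambda$. We use the row sums for $|q-q'|\leq1/\kappa'$ and the exponential bound beyond that distance. This gives
\begin{equation}\label{green}
\sum_{q'}\Gamma(q,q')\,e^{2\kappa'|q-q'|}\leq CT .
\end{equation}

\emph{Step 3: the free model.} Let the $\sX_q$ be independent GOE matrices, normalized by $\E\,\sX_qZ\sX_q=k^{-1}(\Tr Z+Z^{\rm t})$. Let $\chi$ be a coordinate function and let $z\in[-\kappa',\kappa']$. We put
$$
\sm_z=e^{z\chi}\sm e^{-z\chi},\qquad\sN_z=1+\sm_z(\sX+\Sigma).
$$
In this step all operators are compressed to the cavities in one cube of side $10\lambda\ell$.

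Write $\sX=\sum g_\alpha A_\alpha$. Its free model is $\fl+\fl^*$, where $\fl=\sum A_\alpha\otimes l_\alpha$ and the $l_\alpha$ are the creation operators of the full Fock space. We have $\fl^*Z\fl=\E\,\sX Z\sX$ for every matrix $Z$. In particular $\fl^*\sm_z\fl=\Sigma+O(1/k)$. So the free model of $\sN_z$ is
$$
(1+\sm_z\fl^*)(1+\sm_z\fl)+O(1/k).
$$

Let $p_q=\sum_{q'}\Gamma(q,q')e^{2z(\chi(q')-\chi(q))}$. By \eqref{green}, $1\leq p_q\leq CT$. Also
$$
\sum_{q'}F(q,q')\,e^{2z(\chi(q')-\chi(q))}p_{q'}=p_q-1 .
$$
Viewing $p$ as a diagonal operator, we get
$$
(\sm_z\fl)^*p\,(\sm_z\fl)\leq p-1+CT/k\leq(1-c/T)\,p .
$$
It follows that $\|(1+\sm_z\fl)^{-1}\|\leq CT^{3/2}$. The same argument with $-z$ bounds the inverse of $1+\sm_z^*\fl$. This bounds the inverse of $1+\fl\sm_z^*$, and hence that of its adjoint $1+\sm_z\fl^*$. Thus the free model of $\sN_z$ has an inverse of norm $O(T^3)$.

We apply \eqref{bbvh} to $\left(\begin{smallmatrix}0&\sN_z\\ \sN_z^*&0\end{smallmatrix}\right)$. Here $\sigma=O(1)$, $v=O(k^{-1/2})$ and $n\leq\lambda^C$, and we take $x=k^{1/4}$. Note that $k^{-1/4}\log\lambda\ll T^{-4}$. So, outside an event of probability $O(e^{-\sqrt k})$, the compression of $\sN_z$ has an inverse of norm at most $T^4$. By \eqref{bbvh} again, we may also require $\|\sX\|\leq3$ in the cube.

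\emph{Step 4: globalization.} By \eqref{mbound} and Cauchy's estimate, $\sm_z$ is $O(1/\gamma)$-Lipschitz in $z$. It therefore suffices to consider $\lambda$ values of $z$. Lemma \ref{select} gives one $\sX$ for which the conclusion of Step 3 holds, up to a constant, for all $z$, all three coordinates, all $I$, and all the cubes centred on a $\lambda\ell$-net.

Cauchy's estimate also bounds the commutator of $\sm_z$ with a function of Lipschitz constant $C/(\lambda\ell)$. The bound is $C\lambda^{-1}\log^2\lambda\ll T^{-4}$. By IMS localization, $\sN_z$ and its adjoint are bounded below by $cT^{-4}$ on the whole space.

This remains true for complex $z$ with $|\operatorname{Re}z|\leq\kappa'$. By analytic continuation from imaginary $z$, the matrix entries of $\sN_z^{-1}$ are those of $e^{z\chi}\sN_0^{-1}e^{-z\chi}$. Hence $\sN_0^{-1}$ decays at rate $\kappa'/3$. Finally
$$
(\cH'-\mathrm iP'P'^*)^{-1}=\mathcal M^{-1}-\mathcal M^{-1}(\sX+\Sigma)\sN_0^{-1}\mathcal M^{-1},
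$$
where the middle factors act on the cavities. Since $\kappa'\gg1/\ell_{j+1}$, the proposition follows.
\end{proof}

\subsection{The mass term}
After $J-1$ steps we have systems $(\cH_I,P)$ of range $\ell_J$, with the common ports $\cP=\cP_J$. Put
$$
g_I=P^*(\cH_I-\mathrm iPP^*)^{-1}P .
$$
This operator is equal to its transpose, and $\im g_I=g_I^*g_I=g_Ig_I^*$.

Choose functions $\chi_1,\dots,\chi_{m'}$ with $\sum\chi_a^2=1$ and with Lipschitz constants $O(1/L)$, such that $\chi_a$ vanishes within distance $L$ of the complement of $O_a$. We claim that
\begin{equation}\label{intertwine}
\|\chi_ag_I-g_{I'}\chi_a\|=o(1)\qquad\text{if $I$ and $I'$ differ only by $a$.}
\end{equation}
First, the three lines argument used for \eqref{mbound} gives $\|[\chi_a,g_I]\|\leq C\lambda^{-1}\log^2\lambda$. Second, the two systems coincide within distance $L/2$ of the support of $\chi_a$. The geometric resolvent identity therefore gives $\|\chi_a(g_I-g_{I'})\|\leq\lambda^Ce^{-c\lambda}$. This proves the claim.

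The cavities are joined to one another in trees of diameter less than $L$. So for $I\neq\emptyset$, the operator $g_I$ is a direct sum of finite blocks of diameter $O(L)$. On each block, $1+2\mathrm ig_I$ is a symmetric unitary matrix, and is therefore diagonal in a real orthonormal basis. The eigenvalues of $g_I$ have the form $(x-\mathrm i)^{-1}$ with $x\in\R\cup\{\infty\}$. Truncating $x$, we find a real symmetric matrix $k_I$ with the same blocks, such that
$$
\|k_I\|\leq\lambda,\qquad\|(k_I-\mathrm i)^{-1}-g_I\|\leq2/\lambda .
$$

Let $\gamma_1,\dots,\gamma_{m'}$ be the standard Clifford generators on the exterior algebra of $\R^{m'}$. They are real, symmetric and anticommuting, with square $1$. The generator $\gamma_a$ sends the basis vector $I$ to $\pm I'$, where $I'$ differs from $I$ only by $a$. The operator $\mathsf M=\sum\chi_a\otimes\gamma_a$ acts on $\bigoplus_I\ell^2(\cP)$ and satisfies $\mathsf M^2=1$. We define
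$$
\mathbf H=\cH_\emptyset\oplus\bigoplus_{I\neq\emptyset}(-1)^{|I|}k_I,\qquad\mathbf P=P\oplus1,\qquad\mathcal K=\mathbf H+\mathbf P\mathsf M\mathbf P^* .
$$

\begin{proposition}\label{mass}
The real self-adjoint operator $\mathcal K$ has an inverse of norm at most $\lambda^C$.
\end{proposition}

\begin{proof}
Let $\mathbf G=(\mathbf H-\mathrm i\mathbf P\mathbf P^*)^{-1}$ and $\mathbf g=\mathbf P^*\mathbf G\mathbf P$. Up to $o(1)$, the block $I$ of $\mathbf g$ is $g_I$ if $|I|$ is even and $-g_I^*$ if $|I|$ is odd. By \eqref{intertwine}, $\mathsf M\mathbf g+\mathbf g^*\mathsf M=o(1)$.

Put $Z=1+(\mathsf M+\mathrm i)\mathbf g$. Since $\im\mathbf g=\mathbf g^*\mathbf g$, we have
$$
Z^*Z=1+\mathsf M\mathbf g+\mathbf g^*\mathsf M=1+o(1).
$$
Let $\mathcal Kw=f$, and put $x=(\mathsf M+\mathrm i)\mathbf P^*w$. Then $w=\mathbf G(f-\mathbf Px)$ and $Zx=(\mathsf M+\mathrm i)\mathbf P^*\mathbf Gf$. Hence $\|w\|\leq\lambda^C\|f\|$.
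\end{proof}

\subsection{The wiring}
It remains to replace the long couplings in $\mathcal K$ by local ones.

\begin{proof}[Proof of Theorem \ref{network}]
The quadratic form of $\mathcal K$ is that of $\hat H+\sum t_i\varphi_i\otimes\varphi_i$, evaluated at $w\in H^2(\R^3)$, plus a form $Q$ in scalar \emph{variables}. These variables are the auxiliary coordinates and the numbers $\langle\varphi_i,w\rangle$ for old indices $i\in\cP_1$.

The form $Q$ is a sum of $J$ parts: one for each generation of cavities, and one for the matrices $k_I$ and $\mathsf M$. The variables of the $j$-th part have spacing $r=r_j$. They are coupled only at distances at most $C\varrho_j$ if $j<J$, and at most $CL$ if $j=J$. By \eqref{room}, these distances are at most $r^2/\sqrt\lambda$.

We attach a connected subset of $\R^3$ to each variable, in such a way that the sets of coupled variables meet. Fix $j$ and put $\nu=\lfloor r/R\rfloor$. Cover space by cubes of side $\nu r$, with bounded overlap, so that every coupled pair of the $j$-th part lies in one cube. Cut such a cube $[0,\nu r]^3$ into subcubes of side $r$, indexed by $(a,b,c)\in\{0,\dots,\nu-1\}^3$. A variable in the subcube $(a,b,c)$ receives the following subsets of the cube:
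\begin{itemize}
\item the strip $\{ar\leq x_1\leq(a+1)r,\ x_2=br+cR\}$;
\item the lines $\{x_1=a'r+aR,\ x_3=cr+bR\}$, for $0\leq a'<\nu$;
\item the line $\{x_2=br+aR,\ x_3=cr+bR\}$, which joins the preceding lines;
\item a segment, inside the subcube, from the position of the variable to its strip.
\end{itemize}
The lines of $(a,b,c)$ meet the strip of $(a',b',c')$ at the point $(a'r+aR,\,b'r+c'R,\,cr+bR)$. So each set is connected, and any two of them meet. The numbers $ar+bR$ are $R$-separated. Hence a ball of radius $R$ meets an absolutely bounded number of these sets.

For each variable we take the union of its sets over all cubes and all $j$. We then replace this union by the points of the $R$-net within distance $2R$ of it. These points are the vertices of a tree with edges of length at most $4R$, and we root it near the position of the variable. Each tree has at most $\lambda^C$ vertices, and each point of the net lies on an absolutely bounded number of trees.

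At each vertex $v$ of each tree we use two nodes, with coordinates $z_v$ and $\xi_v$. We add to the form the term $2\xi_vd_v$, where $d_v=z_{v'}-z_v$ and $v'$ is the parent of $v$. At the root of the tree of $\langle\varphi_i,w\rangle$ we take $d_v=\langle\varphi_i,w\rangle-z_v$. At the root of the tree of an auxiliary coordinate we omit $\xi_v$. Each term of $Q$ is now evaluated at a common vertex of the two trees involved. Unused nodes receive the diagonal entry $1$. This defines $M_*$, $h$ and $\Phi_0$.

Take as coordinates $w$, the values $z$ at the roots of the auxiliary coordinates, and the vectors $d$ and $\xi$. This change of coordinates and its inverse have norm at most $\lambda^C$. The form becomes
$$
\mathcal K(w,z)+2\langle\xi,d\rangle+\langle d,Z(w,z,d)\rangle,\qquad\|Z\|\leq\lambda^C .
$$
The corresponding linear system is triangular. We solve first for $d$, then for $(w,z)$ by Proposition \ref{mass}, and then for $\xi$. All the bounds are of the form $\lambda^C$.
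\end{proof}

\begin{remark}\label{dimension}
In dimension $p$, one generation of cavities multiplies $r$ by about $T^{1/p}$ and $\ell$ by about $T^{1/2}$. There is room for $(\ell/r)^{2p}$ couplings in a volume $\ell^p$ only if $\ell\ll r^2$. So the method requires $p<4$.
\end{remark}

\section{Proof of the main theorem}

We can now realize the nodes of Section 5 by the resonators of Section 4.

\begin{proof}[Proof of Theorem \ref{main}]
The potential $U$ is arbitrarily close to $V-E$. It is therefore enough to show that \eqref{hyp} is false for every $\varepsilon\in(0,1)$. Suppose that it holds.

\emph{The centres.} For large $R$, place $M_*$ nodes at each point of an $R$-net. We colour the nodes with an absolute number $m$ of colours, so that nodes of the same colour are $100R$ apart. We complete each colour class to a $100R$-net. Treating the colours in turn, we move each point by at most $R$, so that the union becomes $R/(10m)$-separated. The result is an $R$-configuration in which each node has its own centre, at distance at most $R$.

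\emph{The medium.} Fix an $m$-frame, as given by Proposition \ref{frames}, and put $\hat H=H_{m+1}$. The exponents $N$ below depend on this frame, but neither on $s$ nor on $R$. By Lemma \ref{observe},
$$
\|w\|\leq s^{-N}\big(\|\hat Hw\|+\|\Pi_mw\|\big).
$$
By \eqref{gram}, the $H^1$ norm of $\pi_{m,n}w$ on $D(n,s)$ is at most $s^{-N}\|w\|_{H^1(D_n)}$. We take for the $\varphi_i$ the images under $\pi_{m,n}$ of the normalized Neumann eigenfunctions of $D(n,s)$ with eigenvalue at most $s^{-6N}$. Then \eqref{hypnet} holds with $\lambda=s^{-N_1}$, for some fixed $N_1\geq11$. Note that each $\varphi_i$ is orthogonal to all the resonators.

Let $s$ be small, and choose
$$
R=\big\lceil(2K_*+1)\,\delta_m^{-1}\log\lambda\big\rceil,\qquad\varsigma=e^{-\delta_mR}\leq\lambda^{-2K_*-1}.
$$
Theorem \ref{network} provides $t$, $h$ and $\Phi_0$. We identify each node with its centre. At the remaining centres we put $h_{jj}=1$ and take the column of $\Phi_0$ to be zero. Let $B^0=\sum t_i\varphi_i\otimes\varphi_i$.

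\emph{The couplings.} Let $j\in M_a$, and let $n$ be a lattice point within distance $10R$ of $j$. On $D(n,s)$, the resonator $u_j$ is a multiple of $\psi_a$ by a factor at least $\varsigma^{-5}$. Each of the other resonators is there either zero or a multiple of some $\psi_b$ with $b\neq a$. By \eqref{gram}, and since $N_1$ is large, there is $u^*_{j,n}\in L^2(D(n,s))$ with
$$
\langle u^*_{j,n},u_k\rangle=\delta_{jk},\qquad\|u^*_{j,n}\|\leq\lambda\varsigma^5 .
$$
For each non-zero entry $h_{jk}$, choose a lattice point $n=n(j,k)=n(k,j)$ within $10R$ of both centres. For each non-zero column $\phi_j$ of $\Phi_0$, let $n(j)$ be the lattice point that carries it. We define the point interaction
$$
B=B^0+\sum_j\big(\phi_j\otimes u^*_{j,n(j)}+u^*_{j,n(j)}\otimes\phi_j\big)+\sum_{j,k}h_{jk}\,u^*_{j,n(j,k)}\otimes u^*_{k,n(j,k)} .
$$
Then $\|B-B^0\|\leq\varsigma^4$ and $\|B\|\leq s^{10}$. Let $\mathcal U$ be the operator with columns $u_j$. By Lemma \ref{leak},
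$$
(H+B)\,\mathcal U=\Phi_0+O(\varsigma^4),\qquad\mathcal U^*(H+B)\,\mathcal U=h+O(\varsigma^4).
$$

\emph{The gap.} By Lemma \ref{leak}, every $u\in H^2(\R^3)$ can be written as $u=v+\mathcal Uz$, with $v$ orthogonal to all the $e_j$. Then $Hv=\hat Hv$. With $f=(H+B)u$, we obtain
$$
\begin{pmatrix}\hat H+B^0&\Phi_0\\ \Phi_0^*&h\end{pmatrix}\binom vz=\binom f{\mathcal U^*f}+O(\varsigma^4)(\|v\|+\|z\|).
$$
The matrix on the left has an inverse of norm at most $\lambda^{K_*}\ll\varsigma^{-4}$. Moreover $\|\mathcal U\|\leq Ce^{15\delta_1R}$, which is at most a fixed power of $1/s$. Therefore
$$
\|u\|\leq s^{-N_2}\|(H+B)u\|,
$$
with $N_2$ independent of $s$.

Apply Proposition \ref{imitate} with $K=N_2+1$, and let $w$ be the resulting potential. Given $u$, let $u'$ be its modification for $(A,A')=(w,B)$. Then
$$
\|u'\|\leq s^{-N_2}\|(H+B)u'\|\leq2s^{-N_2}\|(H+w)u\|+s\|u\| .
$$
Together with the bound on $u'-u$, this gives $\|u\|\leq Cs^{-N_2}\|(H+w)u\|$.

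So $0\notin\sigma(U+W+w)$. The potential $W+w$ is a field over $\Omega$, that is, a continuous function on $\X$. For small $s$ its norm is less than $\varepsilon$. This contradicts \eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
For each rational $E$, the set of $V$ with $E\notin\sigma(V)$ is open, and it is dense by Theorem \ref{main}. So the spectrum generically has empty interior.

In dimension three, $\mathcal N$ is continuous for every bounded potential \cite{BK}. By minimality, $\sigma(V)$ is the support of $d\mathcal N$. Hence $\sigma(V)$ has no isolated point, and the labels are dense in $[0,\infty)$ when the gaps are dense. The labels lie in $\Z[\mu]$ by \cite{BKL}.

Let $Z\subset\Omega$ be compact-open. The set of $V$ for which $\mu(Z)$ is an integer combination of labels is open. There are countably many such $Z$, so it remains to show that this set is dense.

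Fix $V$ and $\omega_0\in\Omega$, and let $E_0=\inf\sigma(V)$. Add to $V(\omega_0,\cdot)$ a wide, arbitrarily shallow, compactly supported well $w\leq0$. This creates a simple lowest eigenvalue $E_1<E_0$. For small $t>0$, the well $(1-t)w$ creates a lowest eigenvalue $E_2>E_1$, which lies below $E_0$ and below the rest of the spectrum of both operators.

Let $Z_0$ be a very small compact-open neighbourhood of $\omega_0$. The visits of an orbit to $Z_0$ are far apart, and their surroundings nearly agree with those of $\omega_0$ on large balls. Given disjoint compact-open sets $Z_1,Z_2\subset Z_0$, we put the first well at each visit to $Z_1$ and the second well at each visit to $Z_2$. By IMS localization and the min-max principle, $\mathcal N=\mu(Z_1)$ on an interval between $E_1$ and $E_2$, and $\mathcal N=\mu(Z_1)+\mu(Z_2)$ on an interval above $E_2$. Both numbers are therefore labels.

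Finally, take a large integer $k$ and the Voronoi tiles of a very sparse net. In each tile, write the number of visits to $Z$ as $kn_1+n_2$, with $0\leq n_2<k$. By minimality, the visits to $Z_0$ have uniformly positive density. So we can mark $n_1$ of them for $Z_1$, and $n_2$ others for $Z_2$. Then $\mu(Z)=k\mu(Z_1)+\mu(Z_2)$, which is an integer combination of the two labels.
\end{proof}

\end{document}
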